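\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Zz}{\mathbb Z}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Linear hyperbolic quotients of mapping class groups]
{On linear hyperbolic quotients of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the mapping class group of a closed surface of genus $g \geq 4$
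has no infinite quotient that is both hyperbolic and linear. More precisely,
its image in any hyperbolic group has property (T), and every linear
representation of that image, over any field, has finite image. This answers
the linear case of a question of Behrstock, Hagen, Martin and Sisto. We also
prove that, for $g \geq 3$, a linear representation of the mapping class group
has finite image as soon as it has finite image on a one-holed torus and on a
nonseparating four-holed sphere.
\end{abstract}

\maketitle

\section{Introduction and main results}

In this note $S$ is a closed oriented surface of genus $g \geq 3$ and $\Mod_g$
is its mapping class group. Varieties are defined over $\Cc$. Linear
representations are finite dimensional, over an arbitrary field unless one is
specified. For a compact subsurface $Y \subseteq S$, we write
$\Mod(Y) \subseteq \Mod_g$ for the group of mapping classes supported on $Y$.
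The Dehn twist about a curve $c$ is denoted $T_c$.

Mapping class groups of small complexity have many hyperbolic quotients.
Dahmani, Hagen and Sisto proved this for the five-punctured sphere and the
twice-punctured torus \cite{DHS}. Behrstock, Hagen, Martin and Sisto proved it
for the closed surface of genus two, and they raised the following problem.

\begin{question}\label{question} (\cite{BHMS}.)
Does the mapping class group of every closed oriented surface of positive genus
have an infinite hyperbolic quotient?
\end{question}

It is shown in \cite{BHMS} that the answer would be affirmative if all
hyperbolic groups were residually finite. That hypothesis has since been
disproved \cite{OAI}. The authors of \cite{BHMS} also suggest looking for a
suitable class of residually finite hyperbolic groups in which to carry out the
construction, in analogy with the role of cubulated groups in the proof of the
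virtual Haken conjecture. Such quotients enter Wilton's conditional proof of
the congruence subgroup property as well \cite{W}.

In the negative direction, Bridson proved that a semisimple action of $\Mod_g$
on a complete CAT(0) space of dimension less than $g$ has a fixed point
\cite{Br}. This places no restriction on targets of large dimension. Property
(T) and nonlinearity have recently been studied by Nowak \cite{No} for a
different family of quotients, defined in terms of the Torelli group.

\medbreak Our purpose is to answer Question \ref{question} for linear
hyperbolic groups, with no bound on the dimension.

\begin{theorem}\label{main}
Let $g \geq 4$, and let $Q$ be the image of a homomorphism from $\Mod_g$ to a
hyperbolic group. Then $Q$ has Kazhdan's property (T), and every linear
representation of $Q$ has finite image.
\end{theorem}

A group with property (T) fixes a point whenever it acts on a finite
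dimensional CAT(0) cube complex \cite{NR}. We therefore obtain the following.

\begin{corollary}
Let $g \geq 4$, and let $H$ be a hyperbolic group that is linear or cubulated.
Then every homomorphism $\Mod_g \to H$ has finite image. \qed
\end{corollary}

This applies, for instance, to all cocompact lattices in simple linear Lie
groups of rank one. We do not answer Question \ref{question} for nonlinear
hyperbolic groups; see Remark \ref{limit}.

\medbreak Theorem \ref{main} rests on a local criterion for finiteness. Let
$A \subseteq \Mod_g$ be the group supported on a one-holed torus, and let $L$
be the group supported on a four-holed sphere with connected complement. Both
are well defined up to conjugacy.

\begin{theorem}\label{abstract}
Let $\varphi: \Mod_g \to Q$ be an epimorphism under which every Dehn twist has
finite order. Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $\varphi(A)$ and $\varphi(L)$ are finite;
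\item[(ii)] $\varphi$ has finite image on the monodromy group of some
non-isotrivial family of smooth curves of genus $g$ over a smooth connected
algebraic curve.
\end{itemize}
Then $Q$ has property (T), and every linear representation of $Q$ has finite
image.
\end{theorem}

By case (ii), a linear representation with infinite image in which Dehn twists
have finite order has infinite image on the monodromy of \emph{every} such
family. In case (i) the hypothesis on Dehn twists can be dropped when $Q$ is
linear.

\begin{theorem}\label{linear}
Let $g \geq 3$. A linear representation $\rho$ of $\Mod_g$ has finite image if
and only if $\rho(A)$ and $\rho(L)$ are finite.
\end{theorem}

\medbreak The proofs regard a quotient of $\Mod_g$ by powers of Dehn twists as
the fundamental group of a compact K\"ahler orbifold, as in \cite{AF, EF}. An
infinite linear image, or a failure of property (T), then gives a nonzero nef
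class on $\Mb_g$. The inequalities of Gibney, Keel and Morrison \cite{GKM}
prevent such a class from vanishing on two particular boundary curves.
Cohomology classes on $\Mb_g$ attached to quantum representations were studied
by Deroin and Eynard \cite{DE}. Our treatment of separating twists follows the
ideas of Lasell and Ramachandran \cite{LR} and of Katzarkov \cite{Ka} on chains
of curves with finite monodromy.

\medbreak Section \ref{nef} collects what we need about nef classes on $\Mb_g$,
and Section \ref{curves} explains how quotients of fundamental groups produce
nef classes. In Section \ref{twists} we show that Dehn twists have finite order
in the situations of Theorems \ref{main} and \ref{linear}. The main results are
proved in Section \ref{proofs}.

\section{Nef classes on the moduli space of curves}\label{nef}

We call a real cohomology class of degree two on a projective variety
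\emph{nef} if it has nonnegative degree on every algebraic curve.

The space $H^2(\Mb_g, \Rr)$ is spanned by the Hodge class $\lambda$ and the
boundary classes $\delta_0, \dots, \delta_{\lfloor g/2 \rfloor}$ \cite{AC}. We
write a class in the form
$$D = a\lambda - \sum_{i \geq 0} b_i \delta_i.$$
We shall test $D$ on the following curves, taken from
\cite[Theorem 2.1]{GKM}. In each case the curves being attached are fixed and
smooth, and $1 \leq i \leq g/2$.

\begin{itemize}
\item[(1)] The curve $F_A$: a varying elliptic tail attached to a curve of
genus $g-1$.

\item[(2)] The curve $F_L$: a varying four-pointed rational curve attached at
all four points to a curve of genus $g-3$.

\item[(3)] A varying four-pointed rational curve attached at one point to a
curve of genus $i$, and at the other three to a curve of genus $g-i-2$.

\item[(4)] A varying four-pointed rational curve attached at two points to a
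curve of genus $i-1$, and at the other two to a curve of genus $g-i-1$. When
$i = 1$ the first two points are glued to each other.
\end{itemize}

Up to positive factors, the degrees of $D$ on these curves are, respectively,
\begin{equation}\label{degrees}
a - 12b_0 + b_1, \qquad b_0, \qquad b_i, \qquad 2b_0 - b_i.
\end{equation}
Indeed, a pencil of plane cubics gives
$(\lambda, \delta_0, \delta_1) = (1, 12, -1)$ in (1). In the other cases
$\lambda$ has degree zero. Each of the four marked points contributes $-1$, and
each of the three degenerate fibers contributes $+1$, to the boundary class of
the corresponding node.

\begin{lemma}\label{vanish}
Let $D \in H^2(\Mb_g, \Rr)$ be nef. Then $D = 0$ in either of the following
cases:
\begin{itemize}
\item[(i)] $D \cdot F_A = D \cdot F_L = 0$;
\item[(ii)] $D \cdot F = 0$ for some irreducible projective curve
$F \subseteq \Mb_g$ that meets $M_g$.
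\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{degrees} we have $0 \leq b_i \leq 2b_0$ for $i \geq 1$, and
$a \geq 12b_0 - b_1 \geq 10b_0$. In case (i), $b_0 = 0$. Hence all the $b_i$
vanish, and $a = 12b_0 - b_1 = 0$.

In case (ii), $\delta_i \cdot F \geq 0$ for all $i$, and Moriwaki's inequality
\cite{Mo} reads
$$(8g+4)\, \lambda \cdot F \geq g\, \delta_0 \cdot F
+ \sum_{i \geq 1} 4i(g-i)\, \delta_i \cdot F.$$
The class of $F$ is nonzero, so this forces $\lambda \cdot F > 0$. Using
$4i(g-i) \geq 2g$, we find
\begin{align*}
D \cdot F & \geq a\, \lambda \cdot F
- b_0\Big(\delta_0 + 2\sum_{i \geq 1}\delta_i\Big) \cdot F \\
& \geq \Big(a - \big(8 + \tfrac4g\big)b_0\Big)\, \lambda \cdot F
\ \geq\ \frac{a}{15}\, \lambda \cdot F,
\end{align*}
where the last step uses $g \geq 3$ and $b_0 \leq a/10$. Thus $a = 0$, and then
all the $b_i$ vanish.
\end{proof}

\section{Curves with finite monodromy}\label{curves}

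Let $X$ be a normal variety and $\psi$ a homomorphism defined on $\pi_1(X)$. We
say that an irreducible curve $C \subseteq X$ is \emph{$\psi$-finite} if $\psi$
has finite image on $\pi_1(C^\nu)$, where $C^\nu$ is the normalization of $C$.

We shall use the existence of Shafarevich morphisms in the following form.

\begin{theorem}\label{shaf}
Let $X$ be a normal quasi-projective variety, and let
$\rho: \pi_1(X) \to \GL_n(K)$ be a representation. Suppose either that
$K = \Cc$ and $\rho$ is semisimple, or that $K$ has positive characteristic.
Then there is a holomorphic map $s: X \to Z$ to a normal complex space such
that an irreducible closed algebraic curve in $X$ is contracted by $s$ if and
only if it is $\rho$-finite. If $X$ is projective, then $Z$ can be taken to be
projective. \qed
\end{theorem}

The complex case is \cite[Theorem A]{DYK}, which extends work of Eyssidieux
\cite{E}. The case of positive characteristic is \cite[Theorem A]{DY}.

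\begin{proposition}\label{criterion}
Let $X$ be a smooth connected projective variety, and let
$\psi: \pi_1(X) \to Q$ be an epimorphism. Suppose that every nef class on $X$
that has degree zero on all $\psi$-finite curves has degree zero on all curves.
Then $Q$ has property (T), and every linear representation of $Q$ has finite
image.
\end{proposition}

\begin{proof}
We first use the harmonic map method of Mok \cite{Mok} and Korevaar and Schoen
\cite{KS}. Give $X$ a K\"ahler metric from a projective embedding, and suppose
that $Q$ does not have property (T). Since $Q$ is finitely generated, it has a
unitary representation $\mathcal H$ with nonzero reduced first cohomology
\cite{Sh}. Fix a cocycle $b$ that is not a limit of coboundaries.

Consider the smooth maps $u: \widetilde X \to \mathcal H$ that are equivariant
for the affine action defined by $b$. Their differentials form an affine
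subspace of the $L^2$ one-forms on $X$ with values in the flat bundle with
fiber $\mathcal H$. Let $\beta = \lim du_j$ be the element of least norm in its
closure. It is closed and coclosed, hence smooth and harmonic. By the
Poincar\'e inequality, after subtracting constants the $u_j$ converge locally
in $L^2$ to a map $v$ with $dv = \beta$. This map is equivariant for a cocycle
of $Q$ that is a limit of cocycle representatives of the class of $b$. In
particular $\beta \neq 0$.

By the K\"ahler identities, the components $\beta^{1,0}$ and $\beta^{0,1}$ are
harmonic, hence closed. Therefore
$$\eta = \sqrt{-1}\, \big(\langle \beta^{1,0} \wedge \beta^{1,0} \rangle
- \langle \beta^{0,1} \wedge \beta^{0,1} \rangle\big)$$
is a nonzero closed semipositive $(1,1)$-form, and its class is nef. The
restriction of $v$ to any curve is harmonic. If $C$ is $\psi$-finite, this
restriction descends to a finite cover of $C^\nu$, which is compact, so it is
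constant. Thus $\eta \cdot C = 0$. The hypothesis now implies that $\eta$ has
degree zero on a curve cut out by hyperplanes. This is impossible for a nonzero
semipositive form, so $Q$ has property (T).

\medbreak Now let $\rho$ be a linear representation of $Q$. In characteristic
zero we may assume that the field is $\Cc$, since $Q$ is finitely generated.
Let $\rho^{ss}$ be the semisimplification of $\rho$, and let $s: X \to Z$ be
the map given by Theorem \ref{shaf} for $\rho^{ss} \circ \psi$. The pullback of
an ample class on $Z$ is nef and has degree zero on $\psi$-finite curves. By
hypothesis, $s$ contracts every curve.

By the Lefschetz theorem, there is a smooth curve in $X$ whose fundamental
group maps onto $\pi_1(X)$. Hence $\rho^{ss}(Q)$ is finite. The group $\rho(Q)$
is then virtually nilpotent and has property (T), so it is finite.
\end{proof}

\subsection{Monodromy along the boundary}\label{PL}
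We recall the Picard--Lefschetz description of monodromy near a family of nodal
curves; see \cite[Chapters X and XV]{ACG}. Consider a family of stable,
possibly pointed, curves over a normal variety $X$, which is smooth over a
dense open set $U$. Let $C \subseteq X$ be an irreducible curve. Over a smooth
dense open subset $C^\circ \subseteq C$, all fibers are obtained by pinching a
multicurve $\sigma$ of a fixed topological type.

The map $\pi_1(C^\circ) \to \pi_1(C^\nu)$ is surjective, and every loop in
$C^\circ$ is homotopic in $X$ to a nearby loop in $U$. With a suitable choice
of base path, the monodromy of the nearby loop preserves $\sigma$. On the
complement of $\sigma$ it induces the monodromy of the original loop. This
determines it up to twists about the components of $\sigma$.

\section{The order of Dehn twists}\label{twists}

We begin with an observation of the kind used in \cite{Br}. Let $c$ be an
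essential simple closed curve in $S$. Since $g \geq 3$, some component of $S$
cut along $c$ has genus at least two. The mapping class group of that component
has finite abelianization \cite{Ko}. Therefore
\begin{equation}\label{central}
T_c \text{ is central in a subgroup of } \Mod_g
\text{ with finite abelianization.}
\end{equation}

\subsection{Hyperbolic targets}
Recall that every infinite subgroup of a hyperbolic group contains an element
of infinite order, and that the centralizer of such an element is virtually
cyclic. An infinite virtually cyclic group maps onto $\Zz$ or onto the infinite
dihedral group $D_\infty$. It maps onto $\Zz$ if its center is infinite. The
use of commuting conjugates in the next proof is taken from \cite{BHMS}.

\begin{proposition}\label{hyperbolic}
Let $g \geq 4$, and let $\varphi$ be a homomorphism from $\Mod_g$ to a
hyperbolic group. Then every Dehn twist has finite order under $\varphi$, and
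the groups $\varphi(A)$ and $\varphi(L)$ are finite.
\end{proposition}

\begin{proof}
If $\varphi(T_c)$ had infinite order, the image of the subgroup in
\eqref{central} would be virtually cyclic with infinite center. It would then
map onto $\Zz$, which is impossible.

Glue two three-holed tori $Y$ and $Y'$ along three annuli, and add $g-4$
handles to one of the annuli. The resulting surface is $S$, and both $Y$ and
$Y'$ have connected complement. So some mapping class takes $Y$ to $Y'$, and
the group $G = \varphi(\Mod(Y))$ commutes with a conjugate of itself.

Suppose that $G$ is infinite. That conjugate then centralizes an element of
infinite order, so $G$ is virtually cyclic. The group $\Mod(Y)$ is generated by
the boundary twists, which are central, and the twists about curves that do not
separate $Y$, which form a single conjugacy class \cite[Chapter 4]{FM}. These
generators have finite order in $G$, so $G$ does not map onto $\Zz$. Moreover,
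every centerless quotient of $G$ is generated by one conjugacy class, and so
has cyclic abelianization. Thus $G$ does not map onto $D_\infty$ either. Hence
$G$ is finite.

It remains to see that $\Mod(Y)$ contains conjugates of $A$ and $L$. This is
clear for $A$. Cut $Y$ along a nonseparating curve $c$. From the resulting
five-holed sphere, remove a pair of pants containing one copy of $c$ and one
component of $\partial Y$. What remains is a four-holed sphere whose complement
in $S$ is connected.
\end{proof}

\subsection{Linear targets}
The next proposition is needed only for Theorem \ref{linear}.

\begin{proposition}\label{separating}
Let $\rho$ be a linear representation of $\Mod_g$ such that $\rho(L)$ is
finite. Then every Dehn twist has finite order under $\rho$.
\end{proposition}

\begin{proof}
The subgroup in \eqref{central} preserves each generalized eigenspace of
$\rho(T_c)$. Taking determinants on these spaces shows that the eigenvalues of
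$\rho(T_c)$ are roots of unity. This proves the statement in positive
characteristic, so we may assume that the field is $\Cc$.

Nonseparating twists are conjugate into $L$, so they have finite order. Let $c$
bound a subsurface of genus $h$, where $1 \leq h \leq g/2$.

\medbreak \emph{Reduction to a five-holed sphere.} Choose a sphere
$P \subseteq S$ with boundary curves $d_1, \dots, d_5$, whose complement has
two components. The first has genus $h-1$ and is bounded by $d_1, d_2$. The
second has genus $g-h-2$ and is bounded by $d_3, d_4, d_5$. We may take $c$ to
be a curve in $P$ enclosing $d_1$ and $d_2$.

A curve in $P$ enclosing any other pair of holes is nonseparating in $S$. If
that pair is $\{d_i, d_j\}$ with $i \leq 2 < j$, then the four-holed sphere on
the other side of the curve has connected complement in $S$. The stabilizer of
such a curve in the mapping class group of $P$ therefore has finite image under
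$\rho$.

Let $G$ be the quotient of $\rho(\Mod(P))$ by the finite central subgroup
generated by the $\rho(T_{d_i})$. This group is again linear over $\Cc$, and it
is a quotient of $\pi_1(M_{0,5})$. It suffices to show that $G$ is finite.

\medbreak \emph{A partial compactification.} Let $D_{ij}$ be the ten boundary
divisors of $\Mb_{0,5}$. Contracting $D_{12}$ to a point $p$ gives the del
Pezzo surface $V$ of degree six. The six divisors $D_{ij}$ with
$i \leq 2 < j$ form a hexagon $B \subseteq V \setminus \{p\}$. It is an
anticanonical divisor, and hence is very ample.

By Selberg's lemma, $G$ has a torsion-free subgroup $\Gamma$ of finite index.
Let $M' \to M_{0,5}$ be the corresponding cover. Let $V'$ be the normalization
of $V \setminus \{p\}$ in $M'$, and let $B' \subseteq V'$ be the preimage of
$B$. The local monodromy groups at points of $V \setminus \{p\}$ are generated
by commuting nonseparating twists, so they are finite in $G$. Thus
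$\pi_1(M') \to \Gamma$ factors through an epimorphism
$\psi: \pi_1(V') \to \Gamma$. By Subsection \ref{PL}, each component of $B'$ is
$\psi$-finite. Since $\Gamma$ is torsion-free, $\psi$ is in fact trivial on the
normalization of each component.

A general anticanonical curve $C$ avoids $p$, and
$\pi_1(C \cap M_{0,5}) \to \pi_1(M_{0,5})$ is surjective by the Lefschetz
theorem for quasi-projective varieties \cite{GM}. Such a curve can be chosen
arbitrarily close to $B$. Taking preimages, we obtain the following property.

\smallbreak
\begin{itemize}
\item[$(*)$] Every neighborhood of $B'$ contains an irreducible projective
curve $C'$ such that $\pi_1(C'^{\,\nu}) \to \pi_1(V')$ is surjective.
\end{itemize}

\medbreak \emph{The semisimple part.} Apply Theorem \ref{shaf} on $V'$ to the
semisimplification of a faithful representation of $\Gamma$. The resulting map
$s$ takes $B'$ to a finite set, which has a Stein neighborhood. By $(*)$ we can
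choose $C'$ mapping into that neighborhood. Being compact, $C'$ is contracted
by $s$. So the semisimplification has finite image, and $\Gamma$ is virtually
nilpotent. Repeating the construction with a smaller subgroup, we may assume
that $\Gamma$ is torsion-free and nilpotent.

\medbreak \emph{The nilpotent part.} Let $B'^{\,\nu}$ be the disjoint union of
the normalizations of the components of $B'$, and put
$$N = \ker\big(H^1(V', \Qq) \to H^1(B'^{\,\nu}, \Qq)\big).$$
Some neighborhood of $B'$ deformation retracts onto $B'$. Hence $(*)$ shows
that $H^1(V', \Qq) \to H^1(B', \Qq)$ is injective. So $N$ embeds, as a mixed
Hodge structure, in
$$\ker\big(H^1(B', \Qq) \to H^1(B'^{\,\nu}, \Qq)\big),$$
which is pure of weight zero. On the other hand, $V'$ is normal, so $N$ also
embeds in $H^1(M', \Qq)$. The weights of the latter are at least one, because
$M'$ is smooth. Thus $N = 0$.

Pullback by $\psi$ embeds $H^1(\Gamma, \Qq)$ in $N$. A finitely generated
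torsion-free nilpotent group with first Betti number zero is trivial. Therefore
$\Gamma = 1$ and $G$ is finite.
\end{proof}

\section{Quotients of mapping class groups}\label{proofs}

\emph{Until the end of the proof of Theorem \ref{abstract}, we fix an
epimorphism $\varphi: \Mod_g \to Q$ and an integer $n \geq 1$ such that
$\varphi(T_c)^n = 1$ for all $c$.} Such an integer exists under the hypothesis
of that theorem, because there are finitely many conjugacy classes of Dehn
twists.

\begin{lemma}\label{cover}
There is a smooth connected projective variety $X$ carrying a family of stable
curves of genus $g$, with the following properties.
\begin{itemize}
\item[(i)] The induced map $f: X \to \Mb_g$ is finite and surjective.
\item[(ii)] Let $U = f^{-1}(M_g)$. The composition
$\pi_1(U) \to \Mod_g \to Q$ factors through a homomorphism
$\psi: \pi_1(X) \to Q$, whose image has finite index.
\end{itemize}
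\end{lemma}

\begin{proof}
Consider the stack of twisted stable curves of genus $g$ with stabilizer of
order $n$ at every node \cite{Ch}. It is a smooth proper Deligne--Mumford stack
with coarse space $\Mb_g$. Locally, it is obtained from the stack of stable
curves by extracting $n$th roots of the parameters that smooth the nodes.

Since $g \geq 3$, its generic stabilizer is trivial, so it is a quotient stack
\cite{EHKV}. By the theorem of Kresch and Vistoli \cite{KV}, it admits a finite
flat surjection from a smooth connected projective variety $X$. This gives (i).

The group $\pi_1(X)$ is the quotient of $\pi_1(U)$ by the normal closure of
small loops around the components of $X \setminus U$. By construction, the
monodromy of such a loop has the form $\prod_j T_{c_j}^{n m_j}$, which lies in
the kernel of $\varphi$. Finally, $U$ is finite and surjective over the stack
of smooth curves, so the image of $\pi_1(U)$ has finite index in $\Mod_g$.
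\end{proof}

\begin{lemma}\label{finite-curves}
Let $C \subseteq X$ be an irreducible curve. Then $C$ is $\psi$-finite in each
of the following cases:
\begin{itemize}
\item[(a)] $f(C) = F_A$ and $\varphi(A)$ is finite;
\item[(b)] $f(C) = F_L$ and $\varphi(L)$ is finite;
\item[(c)] $f(C)$ is the closure of the image of the base of a family as in
Theorem \ref{abstract} (ii).
\end{itemize}
\end{lemma}

\begin{proof}
We use the notation of Subsection \ref{PL}. In cases (a) and (b), the
multicurve $\sigma$ bounds a subsurface $Y$. This is a one-holed torus in (a),
and a four-holed sphere with connected complement in (b). Along $C^\circ$, the
pointed curve corresponding to the complement of $Y$ has constant moduli, and
its automorphism group is finite.

Hence a finite index subgroup of $\pi_1(C^\circ)$ fixes the components and the
nodes of the fiber, and acts trivially on that pointed curve. The monodromy of
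the corresponding nearby loops lies in $\Mod(Y)$, since this group contains the
twists about the components of $\sigma$. As $\Mod(Y)$ is conjugate to $A$ or to
$L$, this proves (a) and (b).

In case (c), the family over $C^\circ$ and the given family become isomorphic
over a curve that dominates both bases. So their monodromy groups are
commensurable up to conjugacy, and the claim follows.
\end{proof}

\subsection*{Proof of Theorem \ref{abstract}}
Let $X$, $f$ and $\psi$ be as in Lemma \ref{cover}. We check the hypothesis of
Proposition \ref{criterion} for the map of $\pi_1(X)$ onto its image under
$\psi$. Let $\eta \in H^2(X, \Rr)$ be a nef class that has degree zero on all
$\psi$-finite curves.

The space $\Mb_g$ is a rational homology manifold, so we can form
$D = f_*\eta \in H^2(\Mb_g, \Rr)$. Let $F \subseteq \Mb_g$ be an irreducible
curve. Since $X$ is flat over the stack, the irreducible components $C_j$ of
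$f^{-1}(F)$ are curves mapping onto $F$. The projection formula gives
\begin{equation}\label{transfer}
D \cdot F = \sum_j m_j \, (\eta \cdot C_j),
\qquad \text{with all } m_j > 0.
\end{equation}
In particular $D$ is nef.

By Lemma \ref{finite-curves} and \eqref{transfer}, hypotheses (i) and (ii) of
the theorem imply conditions (i) and (ii) of Lemma \ref{vanish}, respectively.
Therefore $D = 0$. Every irreducible curve in $X$ is one of the $C_j$ for some
$F$, and all terms in \eqref{transfer} are nonnegative. So $\eta$ has degree
zero on all curves.

By Proposition \ref{criterion}, the image of $\psi$ has property (T), and all
its linear representations have finite image. Both properties pass to $Q$,
which contains that image with finite index. \qed

\subsection*{Proof of Theorem \ref{linear}}
The condition is clearly necessary. Suppose that $\rho(A)$ and $\rho(L)$ are
finite. By Proposition \ref{separating}, all Dehn twists have finite order
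under $\rho$. Theorem \ref{abstract} (i) then applies to the linear group
$Q = \rho(\Mod_g)$, and shows that it is finite. \qed

\subsection*{Proof of Theorem \ref{main}}
By Proposition \ref{hyperbolic}, the epimorphism $\Mod_g \to Q$ satisfies the
hypotheses of Theorem \ref{abstract} (i). \qed

\begin{remark}\label{limit}
For nonlinear hyperbolic targets, finiteness on small subsurfaces need not
imply finiteness in general. The quotient of the mapping class group of the
five-punctured sphere by suitable powers of Dehn twists is hyperbolic relative
to the image of a curve stabilizer \cite{DHS}. Dehn filling along a deep finite
index subgroup of that image gives an infinite hyperbolic quotient in which
every curve stabilizer has finite image. Question \ref{question} thus remains
open for nonlinear groups. By Theorem \ref{main}, an affirmative answer in any
genus $g \geq 4$ requires a hyperbolic group with property (T) that has no
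infinite linear quotient.
\end{remark}

\end{document}
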